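\documentclass[12pt,a4paper,oneside]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\II}{\mathrm{II}}
\renewcommand{\phi}{\varphi}

\title[Isoperimetry of minimal submanifolds]{Isoperimetry of minimal submanifolds in codimensions three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{49Q20, 53A10, 53C42, 52A40}

\begin{document}

\begin{abstract}
We prove the sharp isoperimetric inequality for minimal submanifolds of codimension at most four in Euclidean and hyperbolic spaces, establish the sharp Michael--Simon inequality in the same codimensions, and obtain a related estimate for convex partitions of a ball.
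\end{abstract}

\maketitle

\section{Introduction}

Brendle's theorem~\cite{bre2021} concerns a compact $k$-dimensional submanifold $\Sigma\subset\mathbb R^{k+m}$, $k,m\ge 2$, possibly with boundary, with mean curvature vector $H$. It states that every positive smooth function $f$ on $\Sigma$ satisfies
\begin{equation}
\label{eq:michael-simon}
\int_\Sigma \sqrt{|\nabla f|^2+f^2|H|^2}+\int_{\partial\Sigma} f\ \ge\ k\,C^{1/k}\left(\int_\Sigma f^{\frac{k}{k-1}}\right)^{\frac{k-1}{k}}
\end{equation}
with the constant
\begin{equation}
\label{eq:brendle-constant}
C=\frac{(k+m)v_{k+m}}{m\,v_m}=\int_{B^k}(1-|a|^2)^{\frac{m-2}{2}}\,da.
\end{equation}
Here $B^k$ is the closed Euclidean unit ball and $v_k$ is its volume. Inequalities of this form with a non-sharp constant go back to Allard~\cite{all1972} and to Michael and Simon~\cite{ms1973}. A different proof of Brendle's result, by optimal transport, is given in~\cite{be2023}.

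For $m=2$ we have $C=v_k$, which cannot be improved. Putting $f=1$ then shows that a minimal submanifold of codimension at most two obeys the isoperimetric inequality of the flat space $\mathbb R^k$. It is an old conjecture that this is so in every codimension, see the survey~\cite{choe2005}. Carleman~\cite{car1921} proved it for minimal discs. Li, Schoen, and Yau~\cite{lsy1984} proved it for minimal surfaces with weakly connected boundary, and Almgren~\cite{alm1986} for area-minimizing submanifolds of any dimension and codimension. For $m\ge 3$ the constant \eqref{eq:brendle-constant} is less than $v_k$, and to our knowledge the conjecture has remained open there, already for minimal surfaces in $\mathbb R^5$.

The same question is asked in the hyperbolic space $\mathbb H^n$, see~\cite{cg1992b,choe2005}. Denote by $I_k(V)$ the $(k-1)$-volume of the boundary of a ball of volume $V$ in $\mathbb H^k$. A minimal $k$-dimensional $\Sigma\subset\mathbb H^n$ is expected to satisfy $\vol_{k-1}\partial\Sigma\ge I_k(\vol_k\Sigma)$. Choe and Gulliver~\cite{cg1992a} confirmed this for surfaces with radially connected boundary.

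We settle both problems in codimensions three and four. Submanifolds are assumed smooth and embedded; for immersions see Remark~\ref{remark:immersions}.

\begin{theorem}
\label{theorem:main}
Let $k\ge 2$ and $m\le 4$.

\emph{(The Euclidean case)}
For every compact $k$-dimensional submanifold $\Sigma\subset\mathbb R^{k+m}$, possibly with boundary, and every positive smooth function $f$ on it, inequality \eqref{eq:michael-simon} holds with $C=v_k$. Equality occurs only when $\Sigma$ is a flat round ball and $f$ is constant.

\emph{(The hyperbolic case)}
For every compact $k$-dimensional submanifold $\Sigma\subset\mathbb H^{k+m}$, possibly with boundary,
\[
\vol_{k-1}\partial\Sigma+\int_\Sigma |H|\ \ge\ I_k(\vol_k\Sigma).
\]
Equality occurs only when $\Sigma$ is a ball in a totally geodesic $\mathbb H^k$.
\end{theorem}

\begin{corollary}
A compact minimal $k$-dimensional submanifold of $\mathbb R^{k+4}$ or $\mathbb H^{k+4}$ has at least as much boundary volume as the ball of the same volume in $\mathbb R^k$ or $\mathbb H^k$, respectively. In particular, a compact minimal surface of any topology, with area $A$ and boundary length $L$, satisfies $L^2\ge 4\pi A$ in $\mathbb R^6$ and $L^2\ge 4\pi A+A^2$ in $\mathbb H^6$.
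\end{corollary}

The restriction to codimension two in~\cite{bre2021} comes from the lemma of Archimedes: the uniform measure on $\mathbb S^{k+1}$ projects to a uniform measure on $B^k$. The same lemma gave the first tight estimate for the waist of the Euclidean ball~\cite{ak2017ball}. To reach spherical and hyperbolic balls, Akopyan and Karasev~\cite{ak2017} replaced it by a radial map, in a conformal model of the space, along which a certain ratio of densities is monotone. They applied this comparison to the convex \emph{pancakes} of Gromov's proof of the waist theorem~\cite{grom2003}.

Like them, we avoid the Archimedes lemma and work with pancakes. Brendle's normal spaces, once we keep only the points of global contact, cut the unit ball into convex pancakes that do not overlap. In each pancake we use a radial map, centered at a suitable point of that pancake, to show that the part of a sphere missed by the pancake grows with the radius. This allows us to differentiate the volume of the ball twice in the squared radius, whereas the Archimedes lemma corresponds to differentiating once. The second derivative yields two more codimensions. Trading a derivative in the squared radius for two dimensions is familiar from the work of Bezdek and Connelly~\cite{bc2002} on the Kneser--Poulsen conjecture.

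\subsection{Results on higher codimension and on convex partitions}

For $m\ge 5$ we do not reach the sharp constant, but we still gain two codimensions over \eqref{eq:brendle-constant}:

\begin{theorem}
\label{theorem:higher}
For $k\ge 2$ and $m\ge 4$, inequality \eqref{eq:michael-simon} holds with
\[
C=\int_{B^k}(1-|a|^2)^{\frac{m-4}{2}}\,da=\frac{k+m-2}{m-2}\cdot\frac{(k+m)v_{k+m}}{m\,v_m}.
\]
\end{theorem}

The method is seen most clearly in the following discrete statement.

\begin{theorem}
\label{theorem:partition}
Let $B^n$ be the union of compact convex sets $K_1,\ldots,K_N$ with pairwise disjoint interiors. Let $P_1,\ldots,P_N$ be orthogonal projections onto arbitrary $k$-dimensional subspaces, where $k\ge 1$ and $1\le n-k\le 4$. Then
\[
\vol_k P_1(K_1)+\dots+\vol_k P_N(K_N)\ge v_k.
\]
\end{theorem}

For $k=1$ this follows from Bang's plank theorem~\cite{bang1951}. For $n-k\le 2$ it follows from the Archimedes lemma, as in the work of Bezdek and Litvak~\cite{bl2009,bl2016}. In those cases the sets may overlap. For $n-k=3$ the statement with overlaps is false, see Remark~\ref{remark:overlap}.

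\subsection{Outline of the paper}

In Section~\ref{section:pancakes} we define decompositions of a density into pancakes and construct one from a function on a submanifold. In Section~\ref{section:radial} we study a single pancake under a radial map and deduce a lower bound on the total weight of the pancakes. Section~\ref{section:euclidean} contains the proofs of all the Euclidean statements. In Section~\ref{section:hyperbolic} we pass to the half-space model and prove the hyperbolic case of Theorem~\ref{theorem:main}.

\section{Pancakes and notation}
\label{section:pancakes}

From now on $n=k+m$. Points of $B^n$ are denoted by $\xi$, the first basis vector is $e$, and $\xi_1=\langle\xi,e\rangle$. We regard $B^k$ as the section of $B^n$ by the span of the first $k$ basis vectors.

\begin{definition}
\label{definition:pancakes}
Let $\rho$ be a positive continuous function on $B^n$. A \emph{decomposition of $\rho$ into $m$-dimensional pancakes} consists of a finite measure space $(X,\mu)$ and of the following data, depending measurably on $x\in X$: an $m$-dimensional linear subspace $N_x\subset\mathbb R^n$, a vector $a_x\perp N_x$ with $|a_x|<1$, and a function $p_x$ with values in $[0,1]$ on the ball
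\[
F_x=\{y\in N_x : |a_x|^2+|y|^2\le 1\}.
\]
We require that the sets $\{p_x\ge\tau\}$, $\tau>0$, be compact and convex (possibly empty), and that
\begin{equation}
\label{eq:decomposition}
\int_{B^n}\phi\rho\,d\xi=\int_X\int_{F_x}\phi(a_x+y)\,p_x(y)\,dy\,d\mu(x)
\end{equation}
for every bounded Borel function $\phi$.
\end{definition}

If $\rho$ depends only on $\xi_1$, the model example is the family of parallel slices orthogonal to $B^k$, with $p_x=1$ and $d\mu=\rho(a)\,da$. We will see that for $m=4$ no decomposition has smaller total weight $\mu(X)$.

Let us produce such decompositions from a submanifold. The construction is the one of~\cite{bre2021}, which extends Cabr\'e's proof of the classical isoperimetric inequality~\cite{cab2008}. We differ in using global minima instead of local ones, so that the volume estimate becomes an identity.

Let $\Sigma\subset\mathbb R^n$ be a compact $k$-dimensional submanifold with second fundamental form $\II$, mean curvature vector $H=\tr\II$, normal spaces $N_x$, and outer unit conormal $\nu$ along $\partial\Sigma$. Let $u\in C^2(\Sigma)$ satisfy $\partial_\nu u=1$ on $\partial\Sigma$; this condition is void if $\partial\Sigma=\emptyset$. Put
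\[
a_x=\nabla u(x),\qquad \Sigma_0=\{x\in\Sigma\setminus\partial\Sigma : |a_x|<1\}.
\]
For $x\in\Sigma_0$ and $y\in N_x$ define
\begin{gather*}
Q_x(y)=\nabla^2u(x)-\langle\II(x),y\rangle,\\
D_x=\{y\in F_x : u(z)-u(x)\ge\langle a_x+y,z-x\rangle\ \text{for all } z\in\Sigma\}.
\end{gather*}
The set $D_x$ is cut out of $F_x$ by linear inequalities, so it is compact and convex. For $y\in D_x$ the function $u-\langle a_x+y,\cdot\rangle$ on $\Sigma$ has a minimum at $x$, with Hessian $Q_x(y)$. Hence $Q_x(y)\ge 0$ on $D_x$.

\begin{lemma}
\label{lemma:normal}
Every $\xi$ with $|\xi|<1$ equals $a_x+y$ for some $x\in\Sigma_0$ and $y\in D_x$. Suppose, in addition, that
\begin{equation}
\label{eq:trace}
\tr Q_x(y)\le k\,w(x)\,\lambda(a_x+y)\quad\text{for all } x\in\Sigma_0,\ y\in F_x,
\end{equation}
where $w$ is a positive continuous function on $\Sigma$ and $\lambda$ is a positive affine function on $B^n$. Then $\rho=\lambda^{-k}$ has a decomposition into pancakes with $X=\Sigma_0$, $d\mu=w^k\,d\vol_k$, and
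\[
p_x(y)=\frac{\det Q_x(y)}{w(x)^k\lambda(a_x+y)^k}\ \text{ for } y\in D_x,\qquad p_x(y)=0\ \text{ for } y\notin D_x.
\]
If $p_x=1$ almost everywhere on $F_x$, then $x$ is an umbilic point and \eqref{eq:trace} is an equality throughout $F_x$.
\end{lemma}

\begin{proof}
Let $|\xi|<1$. The outer derivative of $u-\langle\xi,\cdot\rangle$ on $\partial\Sigma$ is $1-\langle\xi,\nu\rangle>0$, so every minimum point $x$ of this function is interior. At such a point $\xi=a_x+y$ with $y\in N_x$, and hence $x\in\Sigma_0$ and $y\in D_x$. Thus the representations of $\xi$ in the required form correspond exactly to the minimum points.

Every minimum point is a subgradient at $\xi$ of the convex function
\[
\xi\mapsto\max_{z\in\Sigma}\bigl(\langle\xi,z\rangle-u(z)\bigr).
\]
This function is differentiable almost everywhere, so the representation is unique for almost all $\xi$.

The map $(x,y)\mapsto a_x+y$ is $C^1$ on the normal bundle. Its derivative is block triangular, with diagonal blocks $Q_x(y)$ and the identity of $N_x$. The area formula therefore gives
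\[
\int_{B^n}\phi\rho\,d\xi=\int_{\Sigma_0}\int_{D_x}(\phi\rho)(a_x+y)\det Q_x(y)\,dy\,d\vol_k(x),
\]
which is \eqref{eq:decomposition}.

The inequality of arithmetic and geometric means and \eqref{eq:trace} give $p_x\le 1$. The function $(\det Q_x(y))^{1/k}$ is continuous and concave on $D_x$ by Minkowski's determinant inequality. Hence the sets
\[
\{p_x\ge\tau\}=\bigl\{y\in D_x : (\det Q_x(y))^{1/k}\ge\tau^{1/k}w(x)\lambda(a_x+y)\bigr\}
\]
are compact and convex.

Finally, $p_x(y)=1$ means that $Q_x(y)=w(x)\lambda(a_x+y)\,\mathrm{Id}$. If this holds for almost all $y\in F_x$ then it holds for all of them. Comparing the parts linear in $y$ shows that $\langle\II(x),y\rangle$ is scalar for every $y\in N_x$.
\end{proof}

\section{Behaviour of pancakes under radial maps}
\label{section:radial}

In this section $m\ge 4$. Put $S_t=\{y\in\mathbb R^m : |y|^2=t\}$, and let $\sigma_t$ be the surface measure on $S_t$ divided by $2\sqrt t$, so that $dy=d\sigma_t\,dt$.

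\begin{lemma}
\label{lemma:radial}
Let $D\subset\mathbb R^m$ be compact and convex, and let $\ell$ be an affine function that is nonnegative on the ball $\{|y|^2\le T\}$. Then for $0<t_1<t_2\le T$
\[
\int_{S_{t_2}\setminus D}\ell\,d\sigma_{t_2}\ \ge\ \left(\frac{t_2}{t_1}\right)^{1/4}\int_{S_{t_1}\setminus D}\ell\,d\sigma_{t_1}.
\]
\end{lemma}

\begin{proof}
Call a Borel set $Z\subseteq\mathbb R^m$ \emph{good} if the inequality holds with $S_{t_i}\cap Z$ in place of $S_{t_i}\setminus D$. We are going to split the complement of $D$ into two good sets.

First, every open half-space $U=\{\langle y,\theta\rangle<\tau\}$, $|\theta|=1$, is good. Indeed, slicing by the hyperplanes $\langle y,\theta\rangle=r$ and averaging $\ell$ over each slice we obtain
\[
\int_{S_t\cap U}\ell\,d\sigma_t=\frac{(m-1)v_{m-1}}{2}\int_{-\infty}^{\tau}\ell(r\theta)\,(t-r^2)_+^{\frac{m-3}{2}}\,dr.
\]
The integrand is nonnegative, and $(t_2-r^2)/(t_1-r^2)\ge t_2/t_1$ whenever $r^2<t_1$.

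Let $K=\{|y|^2\le t_1\}$. If $D\cap K=\emptyset$, choose an open half-space $U\supset K$ disjoint from $D$. Then $S_{t_1}\setminus D=S_{t_1}\cap U$ and $S_{t_2}\setminus D\supseteq S_{t_2}\cap U$, and we are done.

Otherwise let $o$ be a minimum point of $\ell$ on $D\cap K$. The open convex set
\[
O=\{y : |y|^2<t_1,\ \ell(y)<\ell(o)\}
\]
is disjoint from $D$. If $O\neq\emptyset$, choose an open half-space $U\supseteq O$ disjoint from $D$. The point $o$ lies in $D$ and in the closure of $O$, so $o\in\partial U$. If $O=\emptyset$, put $U=\emptyset$. In either case $G=\mathbb R^m\setminus\overline U$ is a cone with apex $o$, and
\begin{equation}
\label{eq:increasing}
\ell(y)\ge\ell(o)\quad\text{for } y\in S_{t_1}\cap G,
\end{equation}
because a point of $S_{t_1}$ with $\ell(y)<\ell(o)$ belongs to the closure of $O$. The complement of $D$ is the disjoint union of $U$, $G\setminus D$, and a subset of a hyperplane, which is $\sigma_t$-null. It remains to show that $G\setminus D$ is good.

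We use the radial map with center $o$ from $S_{t_1}$ to $S_{t_2}$. For a unit vector $\theta$ and $t\ge t_1$ put
\[
q=\sqrt{\langle o,\theta\rangle^2+t-|o|^2},\qquad s=q-\langle o,\theta\rangle,\qquad y_t=o+s\theta.
\]
Then $y_t\in S_t$ and $q=\langle y_t,\theta\rangle$. The directions with $s>0$ parametrize $S_t\setminus\{o\}$, and in this parametrization
\[
d\sigma_t=\frac{s^{m-1}}{2q}\,d\theta .
\]
Since $|o|^2\le t$, we have $q\ge|\langle o,\theta\rangle|$, and therefore $s\le 2q$. We also have $q^2\le t$ and $\partial_t s=\partial_t q=1/(2q)$. Thus along every ray with $s>0$
\begin{equation}
\label{eq:jacobian}
\partial_t\log\frac{s^{m-1}}{2q}=\frac1{2q}\left(\frac{m-1}{s}-\frac1q\right)\ge\frac{m-3}{4q^2}\ge\frac1{4t}.
\end{equation}
So the map $y_{t_1}\mapsto y_{t_2}$ is injective and expands the measure by a factor of at least $(t_2/t_1)^{1/4}$.

Suppose that $y_{t_1}\in G\setminus D$. The point $y_{t_2}$ lies further along the same ray. It belongs to $G$ since $G$ is a cone with apex $o$, and it does not belong to $D$ since $D$ is convex and contains $o$. By \eqref{eq:increasing}, $\ell$ does not decrease along this ray, so $\ell(y_{t_2})\ge\ell(y_{t_1})\ge 0$. Hence $G\setminus D$ is good.
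\end{proof}

Now we sum this estimate over the pancakes. Consider a decomposition of a density $\rho$ depending only on $\xi_1$, and an affine function $\ell\ge 0$ on $B^n$, also depending only on $\xi_1$. For $0\le s\le 1$ put
\begin{align*}
W(s)&=\int_{|\xi|^2\le s}\ell\rho\,d\xi=v_m\int_{B^k}\ell(a)\rho(a)\,(s-|a|^2)_+^{m/2}\,da,\\
E(s)&=v_m\int_X\ell(a_x)\,(s-|a_x|^2)_+^{m/2}\,d\mu(x).
\end{align*}
The function $E$ is what \eqref{eq:decomposition} would give for $W$ if every $p_x$ were equal to $1$. Both functions are $C^1$. By dominated convergence they have second derivatives from the left at $s=1$, and with $\varkappa=m(m-2)v_m/4$ these are
\begin{equation}
\label{eq:second}
W''(1)=\varkappa\int_{B^k}\ell\rho\,(1-|a|^2)^{\frac{m-4}{2}}da,\qquad E''(1)=\varkappa\int_X\ell(a_x)(1-|a_x|^2)^{\frac{m-4}{2}}d\mu .
\end{equation}

For $0<t\le 1-|a_x|^2$ let
\[
g_x(t)=\int_{S_t\subset N_x}\bigl(1-p_x(y)\bigr)\,\ell(a_x+y)\,d\sigma_t(y),
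\]
and let $g_x(t)=0$ for $t\le 0$. The identity \eqref{eq:decomposition} gives
\[
E(s)-W(s)=\int_0^s\gamma(r)\,dr,\qquad \gamma(s)=\int_X g_x(s-|a_x|^2)\,d\mu(x)\ge 0.
\]

The function $1-p_x$ is the integral over $\tau\in(0,1]$ of the indicators of the complements of the compact convex sets $\{p_x\ge\tau\}$. So Lemma~\ref{lemma:radial} shows that $t^{-1/4}g_x(t)$ is nondecreasing for $t>0$. For $|a_x|^2<s_1<s_2$ we have $(s_2-|a_x|^2)/(s_1-|a_x|^2)\ge s_2/s_1$, and hence $s^{-1/4}\gamma(s)$ is nondecreasing as well. The continuous function $\Gamma=E'-W'$ equals $\gamma$ almost everywhere, so
\[
0\le\Gamma(s)\le s^{1/4}\,\Gamma(1)\quad\text{for } 0<s\le 1.
\]
It follows that
\[
E''(1)-W''(1)=\lim_{s\to1-}\frac{\Gamma(1)-\Gamma(s)}{1-s}\ge\frac{\Gamma(1)}4\ge 0.
\]
If $E''(1)=W''(1)$, then $\Gamma$ vanishes identically and $E(1)=W(1)$. For $\ell=1$ the latter says that $\int_X\int_{F_x}(1-p_x)\,dy\,d\mu=0$. In view of \eqref{eq:second} we arrive at the following statement.

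\begin{theorem}
\label{theorem:pancakes}
Let $m\ge 4$. Suppose that a density $\rho$ on $B^{k+m}$ is decomposed into $m$-dimensional pancakes, that $\ell$ is a nonnegative affine function on $B^{k+m}$, and that $\rho$ and $\ell$ depend only on $\xi_1$. Then
\[
\int_X\ell(a_x)\,d\mu(x)\ \ge\ \int_{B^k}\ell(a)\rho(a)\,(1-|a|^2)^{\frac{m-4}{2}}\,da.
\]
If equality holds for $\ell=1$, then for $\mu$-almost every $x$ we have $p_x=1$ almost everywhere on $F_x$.
\end{theorem}

\begin{remark}
\label{remark:overlap}
It is essential that \eqref{eq:decomposition} is an identity, since an inequality cannot be differentiated. Consider the following example, of a kind known from the study of coverings by cylinders (compare~\cite{kad2004}). The unit ball of $\mathbb R^3\times\mathbb R^3$ is covered by the two cylinders $\{|\xi'|^2\le 1/2\}$ and $\{|\xi''|^2\le 1/2\}$, whose bases have total volume $v_3/\sqrt2<v_3$. In particular, there is no positive measure of mass $v_3$ on $B^6$ whose $3$-dimensional projections all have density at most $1$. So no choice of a measure on the ball can substitute for the Archimedes lemma here.
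\end{remark}

\begin{remark}
If $D$ is a ball centered at the origin, the integral in Lemma~\ref{lemma:radial} has a jump as a function of $t$. Its second derivative then has no sign, and the argument cannot be repeated to gain further codimensions. We do not know whether Theorems~\ref{theorem:main} and~\ref{theorem:partition} hold in codimension five.
\end{remark}

\section{Proofs of the theorems in the Euclidean space}
\label{section:euclidean}

\subsection{Proof of Theorem~\ref{theorem:partition}}

Replacing $K_i$ by $(K_i\times\mathbb R^{k+4-n})\cap B^{k+4}$ does not change its projection, so we may assume that $n=k+4$. Let $X$ be the disjoint union of the sets $\{a\in P_i(K_i) : |a|<1\}$, with the $k$-dimensional Lebesgue measure. For a point $a$ of the $i$th set, take the subspace $\ker P_i$, the vector $a$, and the indicator function of $\{y\in\ker P_i : a+y\in K_i\}$. By Fubini's theorem this is a decomposition of $\rho=1$ into pancakes. Theorem~\ref{theorem:pancakes} with $\ell=1$ gives $\mu(X)\ge v_k$, as required. \qed

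\subsection{Proof of Theorem~\ref{theorem:higher} and of the Euclidean case of Theorem~\ref{theorem:main}}

A submanifold of codimension less than $4$ can be placed in $\mathbb R^{k+4}$, so let $m\ge 4$. The function $t^{(k-1)/k}$ is strictly subadditive. Hence it suffices to treat connected $\Sigma$, and equality is possible only for such $\Sigma$.

The left hand side of \eqref{eq:michael-simon} is positive, since there are no closed minimal submanifolds in $\mathbb R^n$. Following~\cite{bre2021}, we multiply $f$ by a constant so that
\begin{equation}
\label{eq:normalization}
\int_\Sigma \sqrt{|\nabla f|^2+f^2|H|^2}+\int_{\partial\Sigma} f=k\int_\Sigma f^{\frac{k}{k-1}}.
\end{equation}
Then \eqref{eq:michael-simon} is equivalent to $\int_\Sigma f^{k/(k-1)}\ge C$. Also, \eqref{eq:normalization} is the solvability condition for the Neumann problem
\[
\dv(f\nabla u)=kf^{\frac{k}{k-1}}-\sqrt{|\nabla f|^2+f^2|H|^2},\qquad \partial_\nu u=1.
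\]
The right hand side of the equation is Lipschitz, so the solution belongs to $C^2(\Sigma)$. For $x\in\Sigma_0$ and $y\in F_x$ we have
\begin{align*}
\tr Q_x(y)&=\Delta u-\langle H,y\rangle\\
&=kf^{\frac1{k-1}}-\frac1f\left(\sqrt{|\nabla f|^2+f^2|H|^2}+\langle\nabla f+fH,\,a_x+y\rangle\right)\le kf^{\frac1{k-1}},
\end{align*}
because $|a_x+y|\le 1$. This is \eqref{eq:trace} with $w=f^{1/(k-1)}$ and $\lambda=1$. Lemma~\ref{lemma:normal} and Theorem~\ref{theorem:pancakes} with $\ell=1$ give
\[
\int_\Sigma f^{\frac{k}{k-1}}\ \ge\ \int_{\Sigma_0} f^{\frac{k}{k-1}}\ \ge\ \int_{B^k}(1-|a|^2)^{\frac{m-4}{2}}\,da.
\]
This proves Theorem~\ref{theorem:higher}. For $m=4$ the last integral is $v_k$.

Suppose that $m=4$ and equality holds. Then $\Sigma_0$ has full measure, and $p_x=1$ almost everywhere on $F_x$ for almost every $x$. By Lemma~\ref{lemma:normal}, such an $x$ is umbilic and the trace estimate is an equality at $y=0$. As $|a_x|<1$, this forces $\nabla f(x)=0$ and $H(x)=0$. By continuity, $f$ is constant and $\II=0$. So $\Sigma$ is a domain in a $k$-plane that gives equality in the classical isoperimetric inequality, and hence it is a ball. \qed

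\section{Proof of the theorem in the hyperbolic space}
\label{section:hyperbolic}

We may again assume that $m=4$. If $V$ is the volume of the ball of radius $R$ in $\mathbb H^k$, then $I_k'(V)=(k-1)\coth R$. Thus $I_k$ is strictly concave. Since $I_k(0)=0$, it is strictly subadditive, and we may assume that $\Sigma$ is connected.

\subsection{The half-space model}

We identify $\mathbb H^n$ with $\{x\in\mathbb R^n : h(x)>0\}$, where $h(x)=\langle x,e\rangle$, with the metric $h^{-2}|dx|^2$. In this section gradients, norms, $\nu$, $\II$, and the integrals are Euclidean, and $H_0=\tr\II$ is the Euclidean mean curvature vector. By the conformal transformation rule, the hyperbolic length of the hyperbolic mean curvature vector equals $|\eta|$, where
\[
\eta=hH_0+k\,e^\perp
\]
and $e^\perp$ is the component of $e$ normal to $\Sigma$. So we need to prove that $P\ge I_k(V)$, where
\[
V=\int_\Sigma h^{-k},\qquad P=\int_{\partial\Sigma}h^{1-k}+\int_\Sigma|\eta|\,h^{-k}.
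\]

For $b>1$, the Euclidean unit ball centered at height $b$ in the half-space model of $\mathbb H^k$ is a hyperbolic ball of radius $R$, with $\coth R=b$. Its hyperbolic volume is
\[
V_b=\int_{B^k}(b+a_1)^{-k}\,da,
\]
and $V_b\to\infty$ as $b\to1$. The divergence theorem for the vector field $(b+a_1)^{1-k}a$ on $B^k$ gives its boundary volume:
\begin{equation}
\label{eq:model}
I_k(V_b)=\int_{B^k}(kb+a_1)(b+a_1)^{-k}\,da=(kb-1)V_b+\int_{B^k}(1+a_1)(b+a_1)^{-k}\,da.
\end{equation}

\subsection{A nonlinear Neumann problem}

Put $\beta(t)=\max\{t,-1\}$.

\begin{lemma}
\label{lemma:neumann}
There exist $u\in C^2(\Sigma)$ and $b\in\mathbb R$ such that
\begin{equation}
\label{eq:neumann}
h^k\dv(h^{1-k}\nabla u)=kb+\beta(\langle\nabla u,e\rangle)-|\eta|,\qquad \partial_\nu u=1.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the space of $C^1$ functions on $\Sigma$ with zero mean. For $z\in\mathcal C$, let $Tz\in\mathcal C$ solve the linear Neumann problem obtained from \eqref{eq:neumann} by putting $z$ instead of $u$ inside $\beta$. The constant $b$ is chosen to make this problem solvable. The $W^{2,q}$ estimates~\cite{adn1959} with $q>k$ show that $T:\mathcal C\to\mathcal C$ is continuous and compact. By the Leray--Schauder theorem~\cite[Theorem 11.3]{gt2001}, $T$ has a fixed point provided that the solutions of $u=\tau Tu$, $\tau\in[0,1]$, form a bounded set.

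Suppose that $u_j=\tau_jTu_j$ and $M_j=\|u_j\|_{C^1}\to\infty$. For some constants $c_j$, the functions $z_j=u_j/M_j$ satisfy
\[
h^k\dv(h^{1-k}\nabla z_j)=c_j+\tau_j\max\Bigl\{\langle\nabla z_j,e\rangle,-\frac1{M_j}\Bigr\}-\frac{\tau_j|\eta|}{M_j},\qquad \partial_\nu z_j=\frac{\tau_j}{M_j}.
\]
Integrating against $h^{-k}$ shows that the $c_j$ are bounded. Hence the $z_j$ are bounded in $W^{2,q}$. A subsequence converges in $C^1$ to a function $z\in\mathcal C$ of norm $1$, which satisfies, for some $c$ and $\tau$,
\[
h^k\dv(h^{1-k}\nabla z)-\tau\max\{\langle\nabla z,e\rangle,0\}=c,\qquad\partial_\nu z=0.
\]
By Schauder theory $z\in C^2(\Sigma)$. The second term has the form $\langle Y,\nabla z\rangle$ with a bounded vector field $Y$. Depending on the sign of $c$, the function $z$ is thus a subsolution or a supersolution of a linear elliptic equation without a zero order term. The strong maximum principle and Hopf's boundary lemma imply that $z$ is constant. Then $z=0$, a contradiction.

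So $T$ has a fixed point $u\in W^{2,q}$. The right hand side of \eqref{eq:neumann} is then H\"older continuous, and $u\in C^2(\Sigma)$.
\end{proof}

\subsection{Proof of the hyperbolic case of Theorem~\ref{theorem:main}}

Take $u$ and $b$ from Lemma~\ref{lemma:neumann}. Multiplying \eqref{eq:neumann} by $h^{-k}$ and integrating, we obtain
\begin{equation}
\label{eq:flux}
P=(kb-1)V+\int_\Sigma\bigl(1+\beta(\langle\nabla u,e\rangle)\bigr)h^{-k}.
\end{equation}
The truncation in $\beta$ makes the last integrand nonnegative on the whole of $\Sigma$.

At a point $x\in\Sigma_0$ the truncation has no effect, and \eqref{eq:neumann} reads
\[
h\Delta u=kb+k\langle a_x,e\rangle-|\eta|.
\]
Substituting $hH_0=\eta-ke^\perp$, we get for $y\in F_x$
\begin{equation}
\label{eq:hyperbolic-trace}
h\tr Q_x(y)=k\bigl(b+\langle a_x+y,e\rangle\bigr)-\bigl(|\eta|+\langle\eta,y\rangle\bigr)\le k\bigl(b+\langle a_x+y,e\rangle\bigr).
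\end{equation}

Let us check that $b>1$. By Lemma~\ref{lemma:normal}, every $\xi$ in the open unit ball equals $a_x+y$ with $Q_x(y)\ge 0$. So $b+\xi_1\ge 0$ for all such $\xi$, that is, $b\ge 1$. For any $b'>b$, condition \eqref{eq:trace} holds with $w=1/h$ and $\lambda=b'+\xi_1$, and Theorem~\ref{theorem:pancakes} with $\ell=1$ gives $V\ge V_{b'}$. Since $V$ is finite and $V_{b'}\to\infty$ as $b'\to 1$, we cannot have $b=1$.

Now we may apply Lemma~\ref{lemma:normal} with $w=1/h$ and $\lambda=b+\xi_1$. It decomposes the density $(b+\xi_1)^{-k}$ into pancakes, and $\mu$ is the hyperbolic volume on $\Sigma_0$. We use Theorem~\ref{theorem:pancakes} twice. The choice $\ell=1$ gives
\begin{equation}
\label{eq:volume}
V\ge\int_{\Sigma_0}h^{-k}\ge V_b.
\end{equation}
The choice $\ell=1+\xi_1$, together with \eqref{eq:model}, gives
\[
\int_{\Sigma_0}\bigl(1+\langle\nabla u,e\rangle\bigr)h^{-k}\ \ge\ \int_{B^k}(1+a_1)(b+a_1)^{-k}\,da=I_k(V_b)-(kb-1)V_b.
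\]
Inserting this in \eqref{eq:flux}, we find that
\[
P\ge I_k(V_b)+(kb-1)(V-V_b).
\]
On the other hand, $I_k$ is concave and $I_k'(V_b)=(k-1)b$, so
\[
I_k(V)\le I_k(V_b)+(k-1)b\,(V-V_b).
\]
Subtracting and using \eqref{eq:volume}, we conclude that
\[
P-I_k(V)\ \ge\ (b-1)(V-V_b)\ \ge\ 0.
\]

If $P=I_k(V)$, then $V=V_b$, and both inequalities in \eqref{eq:volume} are equalities. By Theorem~\ref{theorem:pancakes} and Lemma~\ref{lemma:normal}, almost every point of $\Sigma$ is umbilic and gives equality in \eqref{eq:hyperbolic-trace} at $y=0$, that is, $\eta=0$ there. Being umbilic is a conformally invariant property, so $\Sigma$ is totally geodesic in $\mathbb H^n$. It is therefore a domain in some $\mathbb H^k$, and it is a ball by the equality case of the classical isoperimetric inequality in $\mathbb H^k$, see~\cite{bz1988}. \qed

\begin{remark}
\label{remark:immersions}
The inequalities of Theorems~\ref{theorem:main} and~\ref{theorem:higher} hold for immersed $\Sigma$ as well. Embeddedness was only used for the uniqueness of the minimum point in Lemma~\ref{lemma:normal}. For an immersion, cover $\Sigma$ by finitely many compact sets on each of which it is injective. Over every point of the image keep the preimage with the least value of $u$, breaking ties by the least index of a covering set. Lemma~\ref{lemma:normal} then holds with $\Sigma_0$ replaced by its intersection with the resulting Borel set, and the remaining estimates are unchanged.
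\end{remark}

\end{document}
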